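# On high-dimensional products of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a product of $n$ independent $p\times p$ random matrices, with $n$ and $p$ both large. For complex Gaussian factors, the largest singular values move from Tracy–Widom to normal fluctuations as $n/p$ increases, through a critical regime at $n\asymp p$. Akemann, Burda and Kieburg conjectured that this behaviour does not depend on the distribution of the entries. We prove their conjecture for the largest singular values, for real or complex i.i.d. entries with ten finite moments. No density, symmetry, invariance or moment matching is assumed. The only conditions on $(n,p)$ are $n\to\infty$ and $n=o(p^3)$. The latter is sharp: at $n\asymp p^3$, an explicit shift proportional to the fourth cumulant appears.

*Keywords:* Lyapunov exponents; martingale central limit theorem; products of random matrices; Tracy–Widom distribution; universal asymptotics

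## 1. Introduction

Products of independent random matrices describe how perturbations propagate in chaotic systems, disordered media and deep networks. Their singular values are well understood when only one of the two parameters, the number $n$ of factors or their dimension $p$, is large. For fixed $p$, the log-singular values typically grow linearly in $n$ and have normal fluctuations; see Furstenberg and Kesten [10] and Bougerol and Lacroix [5]. For fixed $n$ and complex Gaussian (Ginibre) factors, the largest singular values have Airy statistics; see Liu, Wang and Zhang [16].

For complex Ginibre factors, the passage between these two behaviours was described by Akemann, Burda and Kieburg [2] and Liu, Wang and Wang [15]. The largest singular value has a Tracy–Widom limit if $n/p\to0$, a normal limit if $n/p\to\infty$, and a new critical limit in between. On the basis of simulations, it was conjectured in [2] that the local statistics are the same for a broad class of non-Gaussian factors.

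The available results on this conjecture rely on rotational invariance. Ahn [1] obtained the critical edge limit for a large class of complex right-unitarily invariant factors. Hanin and Paouris [13] proved normality for real Gaussian factors when $n$ is much larger than $p$. For general i.i.d. entries, Hanin and Jiang [11] obtained the global distribution of the singular values, and Hanin and Nica [12] proved that the norm of the image of a fixed vector is asymptotically log-normal. Neither result gives the fluctuations of the largest singular value when $n=O(p)$. To the best of our knowledge, this problem was open for every non-Gaussian distribution of the entries. In this paper, we solve it in all three regimes.

One of our two proofs draws on the treatment of high-dimensional sign tests by Paindaveine and Verdebout [19]. They reveal the observations one at a time, use spherical symmetry to compute two conditional moments of each increment, and bound the remainder uniformly in the dimension. This yields limits that do not depend on how $p$ grows with $n$. When $n/p\to\infty$, we apply their martingale argument to the successive directions of a few vectors transported by the product. When $n=O(p)$, the limit is not normal. We then exchange the $np$ rows of the factors one at a time for Gaussian rows. Spherical symmetry lets us move each Gaussian factor out of the way, and the errors add up to $O(1/n)$ whatever the size of $p/n$. In particular, no local law for the non-Gaussian product is needed.

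Several other ingredients are borrowed. Lindeberg exchanges for spectral statistics go back to Chatterjee [7], Tao and Vu [21] and Erdős, Yau and Yin [9]. Cut-offs inside the test function are used in [21], and whole observations are exchanged in Pillai and Yin [20]. The commutation in law of invariant factors is standard (Ipsen and Kieburg [14]), and so is the use of volumes of transported frames (Newman [18]; see also [13]).

Section 2 states the results. Section 3 illustrates them and says what is not covered. All proofs are in the Appendix.

## 2. High-dimensional products

Let $\xi$ be a random variable with $\mathrm E\xi=0$, $\mathrm E|\xi|^2=1$ and $\mathrm E|\xi|^{10}<\infty$. Either $\xi$ is real and we put $\beta=1$, or $\xi$ is complex with $\mathrm E\xi^2=0$ and we put $\beta=2$. Its fourth cumulant is
$$\kappa=\mathrm E|\xi|^4-1-2/\beta .$$
Let $X_1,\dots,X_n$ be independent $p\times p$ matrices whose entries are i.i.d. copies of $\xi/\sqrt p$. Denote by $\lambda_1\ge\dots\ge\lambda_p$ the eigenvalues of
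$$S=(X_n\cdots X_1)^*(X_n\cdots X_1).$$
A superscript $G$ refers to the case where $\xi$ is standard Gaussian, with the same $\beta$. Throughout, $p=p_n$ and $n\to\infty$.

### 2.1. The case $n=O(p)$

Put
$$\lambda_+=\frac{(n+1)^{n+1}}{n^n},\qquad Z_j=\Big(\frac pn\Big)^{2/3}\log\frac{\lambda_j}{\lambda_+}.$$
The number $\lambda_+$ is the right endpoint of the Fuss–Catalan distribution of order $n$. The main result of the paper is the following.

**Theorem 2.1.** *Let $n\to\infty$ with $n=O(p)$. Then, for any fixed $k$, $x_1,\dots,x_k\in\mathbb R$ and $\varepsilon>0$,*
$$\mathrm P[Z_j^G\le x_j-\varepsilon,\ j\le k]-o(1)\ \le\ \mathrm P[Z_j\le x_j,\ j\le k]\ \le\ \mathrm P[Z_j^G\le x_j+\varepsilon,\ j\le k]+o(1).$$
*In particular, any weak limit of $(Z_1^G,\dots,Z_k^G)$ is also the weak limit of $(Z_1,\dots,Z_k)$.*

The number of factors may diverge arbitrarily slowly, and only eight moments of $\xi$ are used.

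For $\beta=2$, the Gaussian limits were found in [15]. If $n/p\to0$, then $2^{1/3}Z_1^G$ converges weakly to the GUE Tracy–Widom distribution. If $n/p\to\gamma\in(0,\infty)$, then $\log(\lambda_1^G/p)$ converges weakly to a distribution $F_\gamma$, given by a Fredholm determinant of the critical kernel. Since $\lambda_+/n\to e$, we obtain the following.

**Corollary 2.2.** *Let $\beta=2$ and $n\to\infty$.*

*(i) If $n/p\to0$, then $2^{1/3}(p/n)^{2/3}\log(\lambda_1/\lambda_+)$ converges weakly to the GUE Tracy–Widom distribution.*

*(ii) If $n/p\to\gamma\in(0,\infty)$, then $\log(\lambda_1/p)$ converges weakly to $F_\gamma$.*

### 2.2. The case $n/p\to\infty$

Write $\psi$ for the digamma function, and let $\sigma^2=2n/(\beta p)$ and
$$a_j=\log p+n\Big\{\psi\Big(\frac{\beta(p-j+1)}2\Big)-\log\frac{\beta p}2\Big\}-\frac{\kappa n}{2p^2}\Big(2j-1+\frac2\beta\Big).$$

**Theorem 2.3.** *Let $n/p\to\infty$ with $n=o(p^4)$. Then, for any fixed $k$, the variables $(\log\lambda_j-a_j)/\sigma$, $j=1,\dots,k$, converge jointly in distribution to independent standard normal variables.*

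The distribution of the entries enters only through the last term of $a_j$. This term is negligible with respect to $\sigma$ if and only if $\kappa=0$ or $n=o(p^3)$.

Any sequence $(n,p_n)$ has a subsequence along which either $n=O(p)$ or $n/p\to\infty$. Theorems 2.1 and 2.3 therefore show that the largest singular values fluctuate as in the Gaussian case along every sequence with $n\to\infty$ and $n=o(p^3)$.

## 3. Illustrations

First let $\xi$ be uniform on $\{\pm1,\pm i\}$. The factors are discrete, are singular with positive probability, and have $\kappa=-1$. Still, Corollary 2.2 and Theorem 2.3 show that their product goes through the same three phases as a Ginibre product.

Now let $\xi$ be uniform on $\{\pm1\}$, so that $\beta=1$ and $\kappa=-2$. If $n/p^3\to c\in[0,\infty)$, then $(\log\lambda_j-a_j^G)/\sigma$ is asymptotically normal with variance one and mean $(2j+1)\sqrt{c/2}$. Hence the condition $n=o(p^3)$ cannot be weakened.

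The conjecture in [2] also concerns the bulk of the spectrum and correlated matrices, which we do not treat. For real entries and $n=O(p)$, Theorem 2.1 reduces the problem to real Ginibre factors, but we do not identify the limit in that case.

## Appendix A: Some preliminary lemmas

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The positive constants $c,C$ may depend on fixed parameters, but never on $n$ or $p$. We take $n$ large whenever needed.

**Lemma A.1.** *Let $x$ have independent centered entries with unit variance and bounded eighth moments.*

*(i) For any matrix $M$ and $2\le q\le4$, $\ \mathrm E|x^*Mx-\operatorname{tr}M|^q\le C\|M\|_F^q$.*

*(ii) If the entries are distributed as $\xi$ or as $\bar\xi$, then*
$$\mathrm E[(x^*Mx-\operatorname{tr}M)(x^*M'x-\operatorname{tr}M')]=\operatorname{tr}(MM')+\Big(\frac2\beta-1\Big)\operatorname{tr}(M^\top M')+\kappa\sum_aM_{aa}M'_{aa}.$$

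*(iii) If $W$ has $p$ or $p-1$ independent rows of the form $x^*/\sqrt p$, then $\mathrm P[|Wu|^2<1/2]\le e^{-cp}$ for any unit vector $u$.*

*Proof.* Part (i) is Lemma B.26 in [3], and (ii) follows by expanding the product. For (iii), use the inequality $\mathrm P[\sum(Y_i-\mathrm EY_i)\le-s]\le\exp\{-s^2/(2\sum\mathrm EY_i^2)\}$, valid for independent nonnegative $Y_i$ (see [17]). ∎

In the rest of Appendix A, and in the proof of Theorem 2.1, we assume $n=O(p)$. Put $r=p/n$ and $\eta=c_0r^{-2/3}$, where the constant $c_0$ is chosen so that $\eta\le1/2$. Since $r$ is bounded from below, $\sqrt r\le C/\eta\le C'r$.

Let $d(\mu)=|1-\mu|+\eta$. For a positive semidefinite matrix $T$ with eigenvalues $\mu_j$, define
$$A(T)=\sum_j\frac{\mu_j}{d(\mu_j)},\qquad B(T)=\sum_j\frac{\mu_j}{d(\mu_j)^2},\qquad N_T(x)=\#\{j:\mu_j>e^{\eta x}\}.$$
For $\operatorname{Im}z>0$, define $\Phi_T(z)=\sum_j\operatorname{Log}(1-\mu_j/z)$, with the principal branch. We say that a pair $(V,T)$ is *$K$-regular* if
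$$\|V\|^2\le K,\qquad\|V\|_F^2\le Kr,\qquad A(T)\le Kr,\qquad B(T)\le K\eta^{-2}.$$

**Lemma A.2.** *Fix $w$ with $0<\operatorname{Im}w\le2$, and let $z=e^{\eta w}$.*

*(i) $|z-\mu|\asymp d(\mu)$, uniformly in $\mu\ge0$.*

*(ii) If $T-T'$ has rank at most two, then $|A(T)-A(T')|\le Cr$ and $|B(T)-B(T')|\le C\eta^{-2}$.*

*(iii) If $(V,T)$ is $K$-regular, then $\|V(z-T)^{-1}V^*\|_*\le Cr$ and $\|V(z-T)^{-1}V^*\|_F\le C/\eta$.*

*(iv) For any vector $u$, $\ \Phi_{T+uu^*}(z)=\Phi_T(z)+\operatorname{Log}\{1-u^*(z-T)^{-1}u\}$.*

*Proof.* (i) This follows from $|z-\mu|\ge\operatorname{Im}z\ge c\eta$ and $|z-1|\le C\eta$.

(ii) By interlacing, the eigenvalue counting functions of $T$ and $T'$ differ by at most two. The functions $\mu/d(\mu)$ and $\mu/d(\mu)^2$ have total variations $O(\eta^{-1})$ and $O(\eta^{-2})$.

(iii) Split the spectrum of $T$ at $1/2$. On $[0,1/2]$, the resolvent is bounded, so this part contributes at most $C\|V\|_F^2$ and $C\|V\|\|V\|_F$ to the two norms. On $(1/2,\infty)$, we have $1\le2\mu$, so this part contributes at most $C\|V\|^2A(T)$ and $C\|V\|^2B(T)^{1/2}$.

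(iv) For $0\le s\le1$, the ratio $\det(z-T-suu^*)/\det(z-T)$ equals $1-su^*(z-T)^{-1}u$. It does not vanish, and it moves along a segment starting at $1$, so it avoids $(-\infty,0]$. The identity follows by continuity in $s$. ∎

The next lemma expresses $A$, $B$ and $N_T$ approximately through finitely many values of $\Phi_T$. For $0<\delta\le1$, put
$$H_T(x)=\frac1\pi\operatorname{Im}\big\{2\Phi_T(e^{\eta(x+i\delta)})-\Phi_T(e^{\eta(x+2i\delta)})\big\}.$$

**Lemma A.3.** *(i) $c\eta A(T)\le\operatorname{Im}\Phi_T(e^{i\eta})\le C\eta A(T)+\pi N_T(0)$.*

*(ii) $\operatorname{Re}\{\Phi_T(e^{2i\eta})-\Phi_T(e^{i\eta})\}\asymp\eta^2B(T)$.*

*(iii) For fixed $x$ and $\varepsilon>0$, with $C$ independent of $\delta$,*
$$N_T(x+\varepsilon)-C\delta^3\eta^2B(T)\le H_T(x)\le N_T(x-\varepsilon)+C\delta^3\eta^2B(T).$$
*Moreover, $H_T(x)<1/2$ implies $\|T\|\le e^{\eta x}$.*

*Proof.* (i) The angle $\phi=\arg(1-\mu e^{-i\eta})\in[0,\pi)$ satisfies $\sin\phi\asymp\eta\mu/d(\mu)$, and $\phi\le\pi/2$ when $\mu\le1$.

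(ii) An eigenvalue $\mu$ contributes
$$\frac12\log\Big\{1+\frac{2\mu(\cos\eta-\cos2\eta)}{|e^{i\eta}-\mu|^2}\Big\}.$$
The fraction is of order $\eta^2\mu/d(\mu)^2$, which is bounded.

(iii) Let $\theta=\delta\eta$. Then $H_T(x)=\sum_jh(\log\mu_j-\eta x)$, where
$$\pi h(u)=2\arg(1-e^{u-i\theta})-\arg(1-e^{u-2i\theta}).$$
We have $h(-\infty)=0$, $h(\infty)=1$ and
$$h'(u)=\frac{\sin\theta\,(1-\cos\theta)(\cosh u+1+\cos\theta)}{\pi(\cosh u-\cos\theta)(\cosh u-\cos2\theta)}.$$
Thus $h$ is a symmetric distribution function, and $h(0)=1/2$ gives the last claim. Integrating $h'(u)\le C\theta^3\cosh u/(\cosh u-1)^2$ yields
$$|h(u)-\mathbb I[u>0]|\le\frac{C\theta^3}{\min(|u|,1)(\cosh u-1)}.$$
Take $u=\log\mu-\eta x$ with $|u|\ge\varepsilon\eta$. Then $2(\cosh u-1)=(\mu-e^{\eta x})^2/(\mu e^{\eta x})\ge c\,d(\mu)^2/\mu$, so the bound is at most $C\delta^3\eta^2\mu/d(\mu)^2$. Summing over the eigenvalues gives the result. ∎

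The following lemma is the only information on the Gaussian model that the proof of Theorem 2.1 requires. It rests on an equation of Schwinger–Dyson type; related equations appear in the enumeration of constellations [6].

**Lemma A.4.** *Let $T=S^G/\lambda_+$. Then $\mathrm EA(T)\le Cr$, $\mathrm EB(T)\le C\eta^{-2}$, and $\mathrm EN_T(x)\le Ce^{-cx}$ for all $x\ge0$.*

*Proof.* We drop the superscript $G$. The main step is to find an absolute constant $L\ge1$ such that
$$\mathrm E\operatorname{tr}T^k\le Crk^{-3/2},\qquad1\le k\le k_0:=\max\{1,\lfloor(r/L)^{2/3}\rfloor\}.\tag{A.1}$$
For $k=1$, this follows from $\mathrm E\operatorname{tr}S=p$.

*A recursion.* Let $S_t=(X_t\cdots X_1)^*(X_t\cdots X_1)$ and $S_0=I$. For $b\ge1$ and a possibly empty list $\mathbf k=(k_i)$ of positive integers, put
$$m_t(b;\mathbf k)=\mathrm E\Big[\frac{\operatorname{tr}(S_tS^{b-1})}p\prod_i\frac{\operatorname{tr}S^{k_i}}p\Big]\ge0 .$$
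Fix $t\ge1$, and write $X=X_t$ and $\Gamma=X_{t-1}\cdots X_1$. Then $S_t=\Gamma^*X^*X\Gamma$ and $S=\Gamma^*X^*\Lambda X\Gamma$, where $\Lambda$ is Hermitian and $(\Gamma,\Lambda)$ is independent of $X$. Apply Gaussian integration by parts to the factor $X$ in $S_t$. There are four kinds of contractions:

- with the adjacent $X^*$, which replaces $S_t$ by $S_{t-1}$;
- with the $X^*$ in the $a$th copy of $S$ in the same trace, which turns this trace into $p^{-1}\operatorname{tr}(S_{t-1}S^{a-1})\operatorname{tr}S^{b-a}$;
- if $\beta=1$, with the $X$ in one of these $b-1$ copies, which gives $p^{-1}\operatorname{tr}(S_{t-1}S^{b-1})$;
- with an $X^*$ (or an $X$, if $\beta=1$) in $\operatorname{tr}S^{k_i}$, which merges the two traces into $p^{-1}\operatorname{tr}(S_{t-1}S^{b+k_i-1})$.

Therefore,
$$\begin{aligned}m_t(b;\mathbf k)\le{}&\Big(1+\frac{b-1}p\Big)m_{t-1}(b;\mathbf k)+\sum_{a=1}^{b-1}m_{t-1}(a;b-a,\mathbf k)\\&+\frac2{p^2}\sum_ik_i\,m_{t-1}(b+k_i;\mathbf k\setminus k_i).\end{aligned}\tag{A.2}$$

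*The solution for $p=\infty$.* Let $\mathcal B(x)$ be the power series solving $\mathcal B=1+x\mathcal B^{n+1}$, and let $\rho_t(b)$ be the coefficient of $x^{b-1}$ in $\mathcal B^{t+1}$. Then $\rho_t(1)=1$, $\rho_0(b)=\rho_n(b-1)$ for $b\ge2$, and
$$\rho_t(b)=\rho_{t-1}(b)+\sum_{a=1}^{b-1}\rho_{t-1}(a)\rho_n(b-a).\tag{A.3}$$
Lagrange inversion gives $\rho_t(j+1)=\frac{t+1}{(n+1)j+t+1}\binom{(n+1)j+t+1}{j}$. For $0\le t\le n$, this binomial coefficient is between one and four times $\binom{(n+1)j}j$. By Stirling's formula,
$$\rho_t(b)\asymp\frac{t+1}{n+1}\,\lambda_+^{b-1}b^{-3/2},\qquad b\ge2,\tag{A.4}$$
with absolute constants. The lower bound also holds for $b=1$. Note that $\lambda_+\asymp n$.

*Induction.* Let $K=b+\sum_ik_i$. We claim that, whenever $LK^{3/2}\le r$,
$$m_t(b;\mathbf k)\le\rho_t(b)\prod_i\rho_n(k_i)\,\exp\Big\{\frac Lr\Big(b^{3/2}-1+\frac tn+\sum_ik_i^{3/2}\Big)\Big\}.\tag{A.5}$$
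We argue by induction on $K$ and, for given $K$, on $t$.

Let $t=0$. If $b\ge2$, use $m_0(b;\mathbf k)=m_n(b-1;\mathbf k)$ and $(b-1)^{3/2}\le b^{3/2}-1$. If $b=1$, then $m_0(1;\mathbf k)$ equals $m_n(k_1;\mathbf k\setminus k_1)$, or equals one if the list is empty.

Let $t\ge1$. All terms in (A.2) have the same $K$. Put $g_a=b^{3/2}-a^{3/2}-(b-a)^{3/2}$ and $\pi_a=\rho_{t-1}(a)\rho_n(b-a)/\rho_t(b)$. By (A.2), (A.3) and the induction hypothesis, the ratio of the two sides of (A.5) is at most
$$e^{-L/p}\Big\{1-\sum_{a=1}^{b-1}\pi_a(1-e^{-Lg_a/r})+\frac{b-1}p+\frac{2e}{p^2}\sum_i\frac{k_i\,\rho_{t-1}(b+k_i)}{\rho_t(b)\rho_n(k_i)}\Big\}.$$
We have $0\le Lg_a/r\le1$. For $a\le b/2$, we also have $g_a\ge ca\sqrt b$ and, by (A.4), $\pi_a\ge ca^{-3/2}/n$. Hence the first sum is at least $cL(b-1)/p$.

By (A.4) again, the last term is at most $Cnb^{3/2}K/p^2\le C(b/p)K^{3/2}/r\le Cb/p$. The ratio is thus at most $\exp[-\{L+cL(b-1)-Cb\}/p]$, where $c$ and $C$ do not depend on $L$. This is at most one for $L$ large, which proves (A.5). Taking $t=n$ and the empty list yields (A.1).

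*Conclusion.* We have $k_0\asymp1/\eta$. For all $\mu\ge0$,
$$\frac\mu{d(\mu)}\le C\sum_{k\le k_0}\mu^k,\qquad\frac\mu{d(\mu)^2}\le C\sum_{k\le k_0}k\mu^k .$$
Indeed, this is clear for $\mu\ge1$, while for $\mu<1$ we have $\mu^{k-1}\ge1/2$ as long as $(k-1)(1-\mu)\le1/2$. By (A.1), $\mathrm EA(T)\le Cr$ and $\mathrm EB(T)\le Cr\sqrt{k_0}\le C\eta^{-2}$. Finally, $\mathrm EN_T(x)\le e^{-k_0\eta x}\,\mathrm E\operatorname{tr}T^{k_0}\le Ce^{-cx}$. ∎

## Appendix B: Proofs of Theorems 2.1 and 2.3

**Proof of Theorem 2.1.** The proof is based on the following comparison.

**Lemma B.1.** *Fix $K$ and $w_1,\dots,w_m$ with $0<\operatorname{Im}w_l\le2$, and let $z_l=e^{\eta w_l}$. Let $F:\mathbb C^m\to[0,1]$, possibly depending on $n$, have real partial derivatives of orders one to three bounded by $K$. Assume that $f(T)=F(\Phi_T(z_1),\dots,\Phi_T(z_m))$ vanishes unless $\|T\|\le K$, $A(T)\le Kr$ and $B(T)\le K\eta^{-2}$. Then*
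$$|\mathrm Ef(S/\lambda_+)-\mathrm Ef(S^G/\lambda_+)|\le C/n.$$

For $x=(x_1,\dots,x_k)$, let $\mathcal A(x)$ be the event that $N_T(x_j)\le j-1$ for all $j\le k$. For $T=S/\lambda_+$, this is the event $\{Z_j\le c_0x_j,\ j\le k\}$. Write $\mathrm P^G$ and $\mathrm E^G$ when $T=S^G/\lambda_+$.

Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. Define
$$J(T)=\chi\Big(\frac{\operatorname{Im}\Phi_T(e^{i\eta})}{K_0r\eta}\Big)\,\chi\Big(\frac{\operatorname{Re}\{\Phi_T(e^{2i\eta})-\Phi_T(e^{i\eta})\}}{K_0}\Big)\,\chi\big(8H_T(x_0)\big),$$
$$I(T)=\prod_{j=1}^k\chi\big(4\{H_T(x_j)-j+1\}\big).$$

Fix $\varepsilon'>0$. By Lemmas A.3 and A.4, we can choose $K_0$ and $x_0$ so that, with $\mathrm P^G$-probability at least $1-\varepsilon'$, the first two factors of $J$ equal one and $N_T(x_0-\varepsilon)=0$.

Where the second factor is nonzero, $\eta^2B(T)\le CK_0$. We can therefore fix $\delta$ so small that, on this set, the error terms in Lemma A.3(iii) are at most $1/8$ at each of $x_0,\dots,x_k$. Then $\mathrm E^G[1-J]\le\varepsilon'$ and
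$$\mathbb I[\mathcal A(x-\varepsilon)]\,J\le IJ\le\mathbb I[\mathcal A(x+\varepsilon)]\,J.$$

By Lemma A.3, and since $r\eta\ge c$, both $J$ and $IJ$ satisfy the assumptions of Lemma B.1. Hence
$$\mathrm P[\mathcal A(x-\varepsilon)]\le\mathrm E[IJ]+\mathrm E[1-J]\le\mathrm P^G[\mathcal A(x+\varepsilon)]+\varepsilon'+O(1/n).$$
The same holds with the two models interchanged. As $x$, $\varepsilon$ and $\varepsilon'$ are arbitrary, the theorem follows. ∎

To prove Lemma B.1, we need to show that the fourth cumulant has a small effect. This is the purpose of the next lemma.

**Lemma B.2.** *Let $W$, $Y$ and $Q_0$ be independent $p\times p$ matrices, one prescribed row of $W$ being zero. Assume that the other entries of $W$ and the entries of $Y$ are independent, each distributed as $\xi/\sqrt p$ or as its Gaussian version. With $z$ as in Lemma A.2, put*
$$Q=YQ_0,\qquad T_0=Q^*W^*WQ,\qquad R=Q(z-T_0)^{-1}Q^*.$$
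*Let $\mathcal E$ be the event that $(Q,T_0)$ and $(Q_0,T_0)$ are $K'$-regular, for a fixed $K'$. Then $\mathrm E[|R_{aa}|^2\,\mathbb I[\mathcal E]]\le C/n^2$ for all $a$.*

**Proof of Lemma B.1.** *Reduction to one row.* Let $G$ be a Ginibre matrix independent of a square matrix $Q$. The law of $G$ is invariant under left and right rotations and under $G\mapsto G^*$. Hence $GQ$ and $QG$ have singular values with the same joint law.

With independent Ginibre matrices $G_s$, consider the products $X_t\cdots X_1G_1\cdots G_{n-t}$, $t=n,\dots,0$. We pass from one to the next by replacing the leftmost factor with a Ginibre matrix, one row at a time, and then moving it to the right end. The difference to be bounded is thus a sum of $np$ terms of the form
$$\mathrm E\big[f(T_0+p^{-1}Q^*xx^*Q)-f(T_0+p^{-1}Q^*gg^*Q)\big].\tag{B.1}$$
Here $Q$ is $\lambda_+^{-1/2}$ times the product of the other $n-1$ factors, $Y$ is the leftmost of these, and $W$, $Q_0$, $T_0$ are as in Lemma B.2. The vectors $x$ and $g$ are independent of $(W,Y,Q_0)$; the entries of $x$ are distributed as $\bar\xi$ and those of $g$ are standard Gaussian. It suffices to show that (B.1) is $O(n^{-2}p^{-1})$.

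*Regularity.* By Lemma A.2(ii), both terms in (B.1) vanish unless
$$\|T_0\|\le K,\qquad A(T_0)\le Cr,\qquad B(T_0)\le C\eta^{-2}.$$
These bounds imply $\operatorname{tr}T_0\le Cr$. Apply Lemma A.1(iii) to $W$ and the left singular vectors of $Q$, and to $Y$ and the left singular vectors of $Q_0$. Outside an event of probability $2pe^{-cp}$, we obtain
$$\|Q_0\|^2\le2\|Q\|^2\le4\|T_0\|,\qquad\|Q_0\|_F^2\le2\|Q\|_F^2\le4\operatorname{tr}T_0.$$
For $K'$ large, we may therefore restrict (B.1) to the event $\mathcal E$ of Lemma B.2, at a cost $O(pe^{-cp})$.

*Expansion.* Condition on $(W,Y,Q_0)$ in $\mathcal E$, and put
$$R_l=Q(z_l-T_0)^{-1}Q^*,\qquad\tau_l=p^{-1}\operatorname{tr}R_l,\qquad\zeta_l=p^{-1}x^*R_lx-\tau_l.$$
By Lemma A.2(iii), $|\tau_l|\le C/n\le1/4$ and $\|R_l\|_F\le C/\eta$. By Lemma A.2(iv), the first term in (B.1) is $F$ evaluated at the points
$$\Phi_{T_0}(z_l)+\operatorname{Log}(1-\tau_l-\zeta_l),\qquad l=1,\dots,m.$$
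For $\max_l|\zeta_l|\le1/4$, Taylor's formula writes this term as a polynomial of degree two in the $\zeta_l$ and $\bar\zeta_l$, plus a remainder $O(\max_l|\zeta_l|^3)$. The coefficients are bounded and do not depend on $x$. Since $F$ is bounded, the remainder estimate also holds when $\max_l|\zeta_l|>1/4$.

The same polynomial serves for $g$, and the linear terms have mean zero. By Lemma A.1(i)–(ii), the conditional difference is at most
$$Cp^{-2}\sum_{l,a}|(R_l)_{aa}|^2+C(p\eta)^{-3}.$$
By Lemma B.2, the first term has expectation $O(n^{-2}p^{-1})$ on $\mathcal E$. The second is of order $r^2/p^3=n^{-2}p^{-1}$. The result follows. ∎

**Proof of Lemma B.2.** Let $u$ be the $a$th column of $W$, let $y^*$ be the $a$th row of $Y$, and put $v=Q_0^*y$. Then $WQ=D+uv^*$, where $(D,Q_0)$ is independent of $(u,y)$. Let $\Gamma=(z-D^*D)^{-1}$ and
$$\alpha=v^*\Gamma v,\quad\alpha_1=v^*\Gamma D^*u,\quad\alpha_2=u^*D\Gamma v,\quad\alpha_3=u^*(I+D\Gamma D^*)u.$$

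For $h=(z-T_0)^{-1}v$, we have $R_{aa}=v^*h$ and
$$h=s\,\Gamma v+R_{aa}\Gamma D^*u,\qquad s=1+u^*Dh+|u|^2R_{aa}.$$
Multiplying on the left by $v^*$ and by $u^*D$ gives $(1-\alpha_1)R_{aa}=\alpha s$ and $(1-\alpha_2)s=1+\alpha_3R_{aa}$. Hence
$$\{(1-\alpha_1)(1-\alpha_2)-\alpha\alpha_3\}R_{aa}=\alpha.\tag{B.2}$$

The matrix $T_0-D^*D$ has rank at most two. By Lemma A.2(ii), $\mathcal E$ is contained in the event that $(Q_0,D^*D)$ is $K''$-regular, for some fixed $K''$. Condition on $(D,Q_0)$ in this larger event.

By Lemma A.2(iii), $Q_0\Gamma Q_0^*$ has nuclear norm $O(r)$ and Frobenius norm $O(1/\eta)$. The same is true of $D\Gamma D^*$, whose singular values are the numbers $\mu/|z-\mu|$, with $\mu$ an eigenvalue of $D^*D$; here we use $\mu^2/d^2\le2\mu/d^2+2\mu/d$. Moreover, $Q_0\Gamma D^*$ and $D\Gamma Q_0^*$ have squared Frobenius norms at most $C\|Q_0\|^2B(D^*D)\le C\eta^{-2}$.

All four $\alpha$'s are quadratic forms in $(u,y)$. Their conditional means satisfy $|\mathrm E\alpha|\le C/n$, $\mathrm E\alpha_1=\mathrm E\alpha_2=0$ and $|\mathrm E\alpha_3|\le1+C/n$. By Lemma A.1(i), the fourth central moments of $\alpha,\alpha_1,\alpha_2$ are $O((p\eta)^{-4})$, and that of $\alpha_3$ is $O((p\eta)^{-4}+p^{-2})$.

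Outside an event of conditional probability $O((p\eta)^{-4}+p^{-2})$, we thus have $|\alpha|,|\alpha_1|,|\alpha_2|\le1/10$ and $|\alpha_3|\le3$. In that case (B.2) gives $|R_{aa}|\le2|\alpha|$. On $\mathcal E$, we always have $|R_{aa}|\le C/\eta$. Therefore,
$$\mathrm E[|R_{aa}|^2\,\mathbb I[\mathcal E]]\le C\big\{n^{-2}+(p\eta)^{-2}+\eta^{-6}p^{-4}\big\}\le C/n^2,$$
because $1/(p\eta)\le C/n$ and $\eta^{-6}p^{-4}\asymp n^{-4}$. ∎

**Proof of Theorem 2.3.** Let $m=k+1$. Let $V_0$ be a uniformly distributed $p\times m$ matrix with orthonormal columns, real or complex according to $\beta$, and independent of the factors. Denote by $D_j$ the $j$th leading principal minor of $V_0^*SV_0$, and by $e_j$ the $j$th elementary symmetric polynomial of $\lambda_1,\dots,\lambda_p$, with $D_0=e_0=1$. Put
$$b_j=\sum_{i=1}^j\Big\{\psi\Big(\frac{\beta(p-i+1)}2\Big)-\log\frac{\beta p}2\Big\},\qquad q_j=j\Big(j+\frac2\beta\Big).$$
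We use the following two lemmas.

**Lemma B.3.** *The variables $\{\log D_j-nb_j+\kappa nq_j/(2p^2)\}/\sigma$, $j\le m$, converge jointly in distribution to the partial sums of $m$ independent standard normal variables.*

**Lemma B.4.** *For $j\le m$, $\ \log e_j=\log D_j+j\log p+O_{\mathrm P}(1)$.*

Since $\sigma\to\infty$, these lemmas show that the variables $\{\log(e_j/e_{j-1})-a_j\}/\sigma$, $j\le m$, are asymptotically independent standard normal.

Let $s_j=\sum_{i\ge j}\lambda_i$. We use the inequalities
$$e_j\le e_{j-1}s_j\le je_j,$$
which are familiar from volume sampling [8]. The first holds because the largest element of a $j$-subset is at least $j$. The second follows from $je_j=\sum_{|I|=j-1}\prod_{i\in I}\lambda_i\sum_{l\notin I}\lambda_l$.

Hence $\log s_j=\log(e_j/e_{j-1})+O(1)$. Now $a_j-a_{j+1}\sim n/p$, which dominates $\sigma$. For $j\le k$, it follows that $s_{j+1}/s_j\to0$ in probability. Since $\lambda_j=s_j-s_{j+1}$, we get $\log\lambda_j=\log(e_j/e_{j-1})+O_{\mathrm P}(1)$, which proves the theorem. ∎

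**Proof of Lemma B.3.** Given $V_{t-1}$, put
$$I+\Delta_t=V_{t-1}^*X_t^*X_tV_{t-1},\qquad\mathcal G_t=\{I+\Delta_t\ge I/2\}.$$
On $\mathcal G_t$, let $V_t$ be the Gram–Schmidt orthonormalization of $X_tV_{t-1}$. Otherwise, let $V_t=V_{t-1}$. Write $\Delta_{tj}$ for the leading $j\times j$ block of $\Delta_t$, and define
$$L_{tj}=\mathbb I[\mathcal G_t]\log\det(I+\Delta_{tj}).$$
On $\bigcap_t\mathcal G_t$, we have $\log D_j=\sum_tL_{tj}$.

Let $\ell_{tj}$ be the sum of the squared diagonal entries of the orthogonal projection onto the first $j$ columns of $V_t$. Put $\ell_t=\ell_{tm}$, so that $\ell_{tj}\le\ell_t\le m$. We write $\mathrm E_{t-1}$ for conditional expectation given $V_0,X_1,\dots,X_{t-1}$.

*One step.* Conditionally, $\Delta_t=p^{-1}\sum_{a=1}^p(w_aw_a^*-I)$, where the $w_a$ are i.i.d. copies of $w=V_{t-1}^*x$ and the entries of $x$ are distributed as $\bar\xi$. Rosenthal's inequality gives $\mathrm E_{t-1}|w|^{10}\le C$, and then $\mathrm E_{t-1}\|\Delta_t\|^s\le Cp^{-s/2}$ for $s\le5$.

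Choose a constant $C_1$ with $\mathrm E_{t-1}[|w|^2\,\mathbb I[|w|>C_1]]\le1/4$. Hoeffding's inequality, applied to the entries of $p^{-1}\sum_aw_aw_a^*\,\mathbb I[|w_a|\le C_1]$, shows that $\mathcal G_t$ fails with conditional probability at most $Ce^{-cp}$. In particular, $\mathrm P[\bigcap_t\mathcal G_t]\to1$.

Let $w^{(j)}$ collect the first $j$ coordinates of $w$. Lemma A.1(ii) gives
$$\mathrm E_{t-1}|w^{(j)}|^4=q_j+\kappa\ell_{t-1,j}.\tag{B.3}$$
If $v_a$ denote the rows of $V_{t-1}$, the joint cumulants of $(w,\bar w)$ of orders three to six are bounded by $C\sum_a|v_a|^3\le C\sqrt{\ell_{t-1}}$. Compared with the case of Gaussian entries, therefore:

- $\mathrm E_{t-1}\operatorname{tr}\Delta_{tj}^2$ changes by exactly $\kappa\ell_{t-1,j}/p$;
- $\mathrm E_{t-1}\operatorname{tr}\Delta_{tj}^3$ and $\mathrm E_{t-1}\operatorname{tr}\Delta_{tj}^4$ change by $O(p^{-2}\sqrt{\ell_{t-1}}+p^{-3})$.

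For Gaussian entries, $\mathrm E\log\det(I+\Delta_{tj})=b_j$ by Bartlett's decomposition, and this log-determinant has a bounded second moment. Expand the logarithm to order four on $\mathcal G_t$, in both models. The remainder is $O(\|\Delta_t\|^5)$, and the complement of $\mathcal G_t$ has an exponentially small effect. We obtain
$$\mathrm E_{t-1}L_{tj}=b_j-\frac{\kappa\ell_{t-1,j}}{2p}+O\big(p^{-2}\sqrt{\ell_{t-1}}+p^{-5/2}\big).\tag{B.4}$$
Also, $L_{tj}-\operatorname{tr}\Delta_{tj}$ is $O(1/p)$ in conditional $L^2$-norm, and $|L_{tj}|\le C\|\Delta_t\|$. By Lemma A.1(ii),
$$\operatorname{Cov}_{t-1}(L_{ti},L_{tj})=\frac{2\min(i,j)}{\beta p}+O\Big(\frac{\ell_{t-1}}p+p^{-3/2}\Big),\qquad\mathrm E_{t-1}L_{tj}^4\le\frac C{p^2}.\tag{B.5}$$

*Evolution of the frame.* On $\mathcal G_t$,
$$p\,\ell_{tj}=\frac1p\sum_a\big\{w_a^{(j)*}(I+\Delta_{tj})^{-1}w_a^{(j)}\big\}^2=\{1+O(\|\Delta_t\|)\}\,\frac1p\sum_a|w_a^{(j)}|^4.$$
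By (B.3) and the Cauchy–Schwarz inequality,
$$\mathrm E_{t-1}|p\,\ell_{tj}-q_j|\le C(p^{-1/2}+\ell_{t-1}).$$
Using this twice gives $\mathrm E\ell_t\le C/p$ for $t\ge1$, and then $\mathrm E|p\,\ell_{tj}-q_j|\le Cp^{-1/2}$ for $t\ge2$.

*Summation.* By (B.4),
$$\mathrm E\Big|\sum_{t=1}^n\mathrm E_{t-1}L_{tj}-nb_j+\frac{\kappa nq_j}{2p^2}\Big|\le C(np^{-5/2}+p^{-1}),$$
which is $o(\sigma)$ because $n=o(p^4)$.

Consider the martingale differences $(L_{tj}-\mathrm E_{t-1}L_{tj})/\sigma$. By (B.5), their conditional covariances add up to $\min(i,j)+o_{\mathrm P}(1)$, and their fourth moments add up to $O(1/n)$. The conditional variance and Lindeberg conditions of the martingale central limit theorem ([4], Theorem 35.12) thus hold for every linear combination. The Cramér–Wold device concludes the proof. ∎

**Proof of Lemma B.4.** By Lemma B.3, $D_j>0$, hence $e_j>0$, with probability tending to one. Condition on $S$ with $e_j>0$.

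By the Cauchy–Binet formula and rotational invariance, $D_j/e_j$ is a convex combination of the variables $|\det U_I|^2$. Here $U_I$ ranges over the $j\times j$ submatrices of a uniformly distributed $p\times j$ matrix $U$ with orthonormal columns.

Each of these variables has mean $\binom pj^{-1}$. Writing $U=G(G^*G)^{-1/2}$, with $G$ a standard Gaussian $p\times j$ matrix, also shows that $\mathrm E\log|\det U_I|^2\ge-j\log p-C$. Hence $\Theta=\log(p^jD_j/e_j)$ satisfies $\mathrm Ee^\Theta\le C$ and, by concavity of the logarithm, $\mathrm E\Theta\ge-C$. It follows that $\mathrm E|\Theta|\le C$. ∎
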